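\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,bbm,enumitem}

\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\id}{\textnormal{id}}
\newcommand{\mc}{\mathcal}
\newcommand{\msf}{\mathsf}
\newcommand{\I}{\mathbbm{1}}
\newcommand{\md}{\operatorname{d}\!}
\newcommand{\cst}{\ifmmode \mathrm{C}^* \else $\mathrm{C}^*$\fi}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\kx}{k^{\times}}
\newcommand{\bc}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\B}{B}
\DeclareMathOperator{\LL}{L}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\SU}{SU}
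\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Type I quantum groups which do not come from $q$-deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite field with at least three elements we construct a compact matrix
quantum group which is not of Kac type, has a type I \cst-algebra and a dual of
cubic growth, but has no Drinfeld--Jimbo deformation among its subquotients. We
find its representations, fusion rules and Plancherel measure. The field with
three elements gives a new quantum group structure on the \cst-algebra
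$\mathrm{C}(\SU_q(2))$. The associated Hopf algebras are finitely generated, have
Gelfand--Kirillov dimension $3$ and are not Noetherian.
\end{abstract}

\section{Introduction}
By a theorem of Thoma (\cite{Thoma}), a discrete group is of type I exactly when
it is virtually abelian. Among discrete quantum groups the type I condition leaves
much more room, as the Haar integral of the compact dual is no longer forced to be
a trace. The \cst-algebra of Woronowicz's $\SU_q(2)$ is of type I
(\cite{Woronowicz}), and so are the \cst-algebras of $q$-deformations of other
compact Lie groups and of many of their twists (\cite{LevSoib,NYtwist}).

The Plancherel theorem for type I quantum groups is due to Desmedt
(\cite{Desmedt}). Krajczok (\cite{Krajczok}) expressed their modular objects
through the operators $D_\pi$ which accompany the Plancherel measure. His formulas
led to strong restrictions: the Toeplitz algebra carries no compact quantum group
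structure (\cite{disk}), and neither do various related type I \cst-algebras
(\cite{CKS}). Quantum versions of Thoma's theorem are considered in
\cite{BanicaChirvasitu}, and polynomial growth is studied in \cite{DPR}. The
basic problem is to find out what the type I discrete quantum groups are. To our
knowledge, all non-Kac compact matrix quantum groups known to have a type I
\cst-algebra, or a dual of polynomial growth, are assembled from $q$-deformations
and quantum groups of Kac type. Rigidity theorems such as those of \cite{AS} and
\cite{NYclass} point in the same direction. One could thus expect that, under
either assumption, a non-tracial Haar integral always originates from a
$q$-deformation.

We show that this is not the case. With a finite field $k$ having $m+1\ge 3$
elements we associate a compact matrix quantum group $\GG_k$. Its \cst-algebra is
of type I, its dual has cubic growth and its Haar integral is not tracial. Yet its
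only non-Kac subquotients are $\GG_k$ itself and its quotient by a central subgroup
of order two, and neither is a $q$-deformation (Theorem \ref{thmsub}). The fusion
rules of $\GG_k$ are governed by the Hecke operators of the $(m+1)$-regular tree
rather than by Weyl's character formula (Theorem \ref{thmirr}). For $k=\FF_3$ the
\cst-algebra $\mathrm{C}(\GG_k)$ is isomorphic to $\mathrm{C}(\SU_q(2))$, and
$\Pol(\GG_k)$ is the $\star$-algebra obtained by putting $q=0$ in Woronowicz's
relations. The comultiplication is of course a different one.

The construction also settles a question about Hopf algebras: must a finitely
generated Hopf algebra of finite Gelfand--Kirillov dimension be Noetherian (see the
survey \cite{BrownZhang})? For group algebras this follows from Gromov's theorem
(\cite{Gromov}). The Hopf algebras $\Pol(\GG_k)$ show that the general answer is
negative, even for cosemisimple Hopf algebras over $\CC$. They are not even
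directly finite (Theorem \ref{thmring}).

Several ingredients are borrowed. The fundamental matrix is that of a universal
orthogonal quantum group (\cite{VanDaeleWang}), on which we impose further
relations. These relations were found by gluing the representation category of the
affine group of $k$ to a Tambara--Yamagami category (\cite{TY}), although the
proofs make no use of this. Tensor categories related to Hecke algebras of totally
disconnected groups appear in \cite{AranoVaes}. The underlying \cst-algebras are
known from \cite{Woronowicz,HongSzymanski}; what is new is the quantum group
structure on them.

Sections \ref{secnot} and \ref{secprel} fix the notation and introduce the algebras
and finite data which we need. In Section \ref{secconstr} we define $\GG_k$ and
identify its algebra of functions. Section \ref{secrep} contains the
classification of irreducible representations, and in Section \ref{secplanch} we
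compute the Plancherel measure and the operators $D_\pi$. The main consequences
are drawn in Section \ref{secsub}. In Section \ref{secex} we write out the case
$k=\FF_3$ and relate the general case to quantum lens spaces.

\section{Notation}\label{secnot}
Our reference for compact quantum groups is \cite{NeshTu}. For such a quantum group
$\GG$ we write $\Pol(\GG)$ for its Hopf $\star$-algebra, $\mathrm{C}^u(\GG)$ for
the enveloping \cst-algebra, $S$ for the \textbf{antipode} and $h$ for the
\textbf{Haar integral}. Scalar products are linear in the second variable. If $U$
is a finite dimensional unitary representation, then
$U_{\xi,\eta}=(\omega_{\xi,\eta}\otimes\id)U$ are its matrix coefficients and
$\chi_U=(\Tr\otimes\id)U$ is its \textbf{character}. We have
$\dim\Hom(U,V)=h(\chi_U^*\chi_V)$, and representations with equal characters are
equivalent.

Each $U$ comes with a positive invertible operator $\rho_U$, and
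$\rho_{U\otimes V}=\rho_U\otimes\rho_V$. In an orthonormal basis in which $\rho_U$
has eigenvalues $\rho_i$, the square of the antipode, the \textbf{scaling group}
and the \textbf{modular group} act by
\begin{equation}\label{eqmod}
S^2(U_{i,j})=\tfrac{\rho_i}{\rho_j}U_{i,j},\qquad
\tau_t(U_{i,j})=\bigl(\tfrac{\rho_i}{\rho_j}\bigr)^{\mathrm{i}t}U_{i,j},\qquad
\sigma_t(U_{i,j})=(\rho_i\rho_j)^{\mathrm{i}t}U_{i,j}.
\end{equation}
If $U$ is irreducible, then $\rho_U$ is determined by the first formula together
with $\Tr\rho_U=\Tr\rho_U^{-1}$. We have $h\circ\tau_t=h$ and
$h(ab)=h(b\,\sigma_{-\mathrm{i}}(a))$ for $a,b\in\Pol(\GG)$. The quantum group is
of \textbf{Kac type} if $S^2=\id$.

We will use Woronowicz's criterion (\cite[Proposition 1.1.4]{NeshTu}). Let $A$ be a
unital \cst-algebra generated by the entries of a matrix $(U_{i,j})$ such that
$(U_{i,j})$ and $(U_{i,j}^*)$ are invertible. If $\Delta\colon A\to A\otimes A$ is
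a unital $\star$-homomorphism with $\Delta(U_{i,j})=\sum_l U_{i,l}\otimes U_{l,j}$,
then $(A,\Delta)$ is a compact quantum group. Its Hopf $\star$-algebra is the
$\star$-algebra generated by the elements $U_{i,j}$.

The discrete dual $\wh\GG$ is of \textbf{type I} if the \cst-algebra
$\mathrm{C}^u(\GG)$ is of type I, and $\Irr(\wh\GG)$ is the spectrum of this
\cst-algebra. A \textbf{subquotient} of $\GG$ is a compact quantum group whose Hopf
$\star$-algebra is $B/I$, where $B\subseteq\Pol(\GG)$ is a Hopf $\star$-subalgebra
and $I\subseteq B$ is a Hopf $\star$-ideal. A ring is \textbf{directly finite} if
$ab=\I$ implies $ba=\I$.

\section{Preliminaries}\label{secprel}
We begin with the algebras which will carry the new comultiplications. Let $T$ be
the unilateral shift on $\ell^2(\ZZ_+)$, let $e_{i,j}$ be the matrix units and let
$z\in\mathrm{C}(\TT)$ be the identity function. For $N\ge1$ we put
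\[
\mc{J}=\lin\{e_{i,j}\otimes z^n\,|\,i,j\in\ZZ_+,\ n\in\ZZ\},\qquad
\mc{A}_N=\star\text{-alg}\,(T^N\otimes\I,\ \mc{J})
\subseteq\B(\ell^2(\ZZ_+))\otimes\mathrm{C}(\TT).
\]
Then $\mc{J}$ is an ideal in $\mc{A}_N$. The quotient is the algebra of Laurent
polynomials in the unitary image of $T^N\otimes\I$.

\begin{lemma}\label{lemAN}
The norm closure of $\mc{A}_N$ is its enveloping \cst-algebra, and it is of type I.
Its irreducible representations are the characters vanishing on $\mc{J}$ and the
evaluations at points $\lambda\in\TT$, which act on $\ell^2(\ZZ_+)$.
\end{lemma}

\begin{proof}
A $\star$-representation of $\mc{A}_N$ is a direct sum of one which is
nondegenerate on $\mc{J}$ and one which vanishes on $\mc{J}$. The first acts on a
space $\ell^2(\ZZ_+)\otimes\msf{K}$ by substituting for $z$ a unitary on $\msf{K}$.
The second is given by a single unitary, so it factors through the symbol map of
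the Toeplitz algebra. Both are contractive for the norm of $\mc{A}_N$. The closure
of $\mc{A}_N$ is an extension of $\mathrm{C}(\TT)$ by
$\mc{K}(\ell^2(\ZZ_+))\otimes\mathrm{C}(\TT)$, which gives the other claims.
\end{proof}

From now on $k$ is a finite field with $m+1\ge3$ elements and $q$ is a real number
with
\[
q^2=\tfrac1m.
\]
We fix a nontrivial character $\psi$ of the additive group of $k$ and a
nondegenerate symmetric bicharacter $\bc{\cdot}{\cdot}\colon\kx\times\kx\to\TT$.
Such a bicharacter exists because $\kx$ is cyclic. The dependence on these choices
is suppressed in the notation.

Let $F$ be the \textbf{affine group} of $k$. It has order $m(m+1)$ and is generated
by a copy $\{n_b\}_{b\in k}$ of the additive group and a copy $\{v_a\}_{a\in\kx}$
of the multiplicative group, with $v_an_bv_a^{-1}=n_{b/a}$. In the group algebra
$\CC[F]$ consider the projections
\[
p_x=\tfrac1{m+1}\sum_{b\in k}\psi(-bx)\,n_b\quad(x\in k),\qquad
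f_t=\tfrac1m\sum_{a\in\kx}\bc{a}{t}\,v_ap_0\quad(t\in\kx).
\]
The projections $p_x$ are mutually orthogonal, as are the projections $f_t$, and
\begin{equation}\label{eqF}
\begin{gathered}
\sum_{x\in k}p_x=\I,\qquad \sum_{t\in\kx}f_t=p_0,\qquad
\sum_{g\in F}g=m(m+1)f_1,\\
n_bp_x=\psi(bx)p_x,\qquad v_ap_xv_a^*=p_{ax},\qquad
v_af_t=f_tv_a=\bc{a}{t}^{-1}f_t .
\end{gathered}
\end{equation}

Let $\msf{H}$ be the $2m$-dimensional Hilbert space with an orthonormal basis
$\{e^+_x,e^-_x\,|\,x\in\kx\}$. We define two unitary representations $L,R$ of $F$
on $\msf{H}$:
\begin{equation}\label{eqLR}
\begin{aligned}
L(n_b)e_x^+&=\psi(bx)e^+_x, & L(v_a)e^+_x&=e^+_{ax}, &
R(n_b)e_x^+&=e^+_x, & R(v_a)e^+_x&=\bc{a}{x}e^+_x,\\
L(n_b)e_x^-&=e^-_x, & L(v_a)e^-_x&=\bc{a}{x}^{-1}e^-_x, &
R(n_b)e_x^-&=\psi(-bx)e^-_x, & R(v_a)e^-_x&=e^-_{ax}.
\end{aligned}
\end{equation}
Observe that each $R(n_b)$ commutes with each $L(g)$, $g\in F$.

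\section{Quantum group $\GG_k$}\label{secconstr}
Given elements $\alpha_{x,y},\gamma_{x,y}$ $(x,y\in\kx)$ of a $\star$-algebra, we
form the $2m\times2m$ matrix
\begin{equation}\label{equ}
u=\begin{pmatrix}(\alpha_{x,y})&(-q\gamma_{x,y}^*)\\
(\gamma_{x,y})&(\alpha_{x,y}^*)\end{pmatrix}.
\end{equation}
In each block $x$ is the row index and $y$ is the column index. The first block row
and column correspond to the vectors $e^+_x$, the second to the vectors $e^-_x$. We
label the rows and columns of $u$ by symbols $(+,x)$ and $(-,x)$.

\begin{definition}
Let $A$ be the universal unital $\star$-algebra generated by a unitary
representation of $F$ and elements $\alpha_{x,y},\gamma_{x,y}$, subject to the
conditions that $u$ is unitary and
\begin{equation}\label{eqcov}
g\,u_{\xi,\eta}=u_{L(g)\xi,L(g)\eta},\qquad
u_{\xi,\eta}\,g^{-1}=u_{R(g)\xi,R(g)\eta}\qquad(g\in F,\ \xi,\eta\in\msf{H}).
\end{equation}
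\end{definition}

These relations can be solved completely. We first deal with \eqref{eqcov} and then
with unitarity. In the next two lemmas $B$ is any unital $\star$-algebra equipped
with a unitary representation of $F$.

\begin{lemma}\label{lemcov}
A matrix \eqref{equ} over $B$ satisfies \eqref{eqcov} if and only if
\begin{equation}\label{eqsol}
\alpha_{x,y}=v_x\,s_{y/x},\qquad \gamma_{x,y}=\bc{x}{y}^{-1}v_y\,w\,v_x^*
\qquad(x,y\in\kx)
\end{equation}
for some elements $s_t\in p_{t-1}Bf_t$ $(t\in\kx)$ and $w\in p_1Bp_{-1}$. In this
case $s_t=\alpha_{1,t}$, $w=\gamma_{1,1}$ and
\begin{equation}\label{eqsupp}
\alpha_{x,y}\in p_{y-x}Bf_{y/x},\qquad\gamma_{x,y}\in p_yBp_{-x}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the first block column of $u$. For $g=n_b$, relations \eqref{eqcov} say
that $\alpha_{x,y}\in p_{y-x}Bp_0$ and $\gamma_{x,y}\in p_yBp_{-x}$. For $g=v_a$
they read
\begin{equation}\label{eqv}
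\begin{aligned}
v_a\alpha_{x,y}&=\alpha_{ax,ay},&\alpha_{x,y}v_a^*&=\bc{a}{y/x}\alpha_{x,y},\\
v_a\gamma_{x,y}&=\bc{a}{x}\gamma_{x,ay},&\gamma_{x,y}v_a^*&=\bc{a}{y}\gamma_{ax,y}.
\end{aligned}
\end{equation}
For the second block column, relations \eqref{eqcov} say that
$\alpha^*_{x,y}\in p_0Bp_{y-x}$, $\gamma^*_{x,y}\in p_{-x}Bp_y$ and
\[
\begin{aligned}
\alpha^*_{x,y}v_a^*&=\alpha^*_{ax,ay},&
v_a\alpha^*_{x,y}&=\bc{a}{y/x}^{-1}\alpha^*_{x,y},\\
\gamma^*_{x,y}v_a^*&=\bc{a}{x}^{-1}\gamma^*_{x,ay},&
v_a\gamma^*_{x,y}&=\bc{a}{y}^{-1}\gamma^*_{ax,y}.
\end{aligned}
\]
These are the adjoints of the previous conditions, so they impose nothing new.

Assume that the conditions hold and put $s_t=\alpha_{1,t}$, $w=\gamma_{1,1}$. The
second equation in \eqref{eqv} gives $\alpha_{x,y}=\alpha_{x,y}f_{y/x}$, and the
other three give \eqref{eqsol}. Conversely, elements of the form \eqref{eqsol}
satisfy \eqref{eqsupp} and \eqref{eqv}, by \eqref{eqF} and the symmetry of the
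bicharacter.
\end{proof}

\begin{lemma}\label{lemunit}
The matrix $u$ given by \eqref{equ} and \eqref{eqsol} is unitary if and only if
\begin{equation}\label{eqrel}
s_t^*s_t=f_t,\quad s_ts_t^*=p_{t-1}\quad(t\in\kx),\qquad
w^*w=p_{-1},\quad ww^*=p_1.
\end{equation}
\end{lemma}

\begin{proof}
Up to taking adjoints, the entries of $u^*u$ and $uu^*$ are
\begin{align*}
(u^*u)_{(+,y),(+,y')}&=\textstyle\sum_x
 (\alpha_{x,y}^*\alpha_{x,y'}+\gamma_{x,y}^*\gamma_{x,y'}),\\
(u^*u)_{(-,y),(-,y')}&=\textstyle\sum_x
 (q^2\gamma_{x,y}\gamma_{x,y'}^*+\alpha_{x,y}\alpha_{x,y'}^*),\\
(u^*u)_{(+,y),(-,y')}&=\textstyle\sum_x
 (-q\alpha_{x,y}^*\gamma_{x,y'}^*+\gamma_{x,y}^*\alpha_{x,y'}^*),\\
(uu^*)_{(+,x),(+,x')}&=\textstyle\sum_y
 (\alpha_{x,y}\alpha_{x',y}^*+q^2\gamma_{x,y}^*\gamma_{x',y}),\\
(uu^*)_{(-,x),(-,x')}&=\textstyle\sum_y
 (\gamma_{x,y}\gamma_{x',y}^*+\alpha_{x,y}^*\alpha_{x',y}),\\
(uu^*)_{(+,x),(-,x')}&=\textstyle\sum_y
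 (\alpha_{x,y}\gamma_{x',y}^*-q\gamma_{x,y}^*\alpha_{x',y}).
\end{align*}
The two sums containing $q^2$ are computed from the orthogonality of characters of
$\kx$ and the equality $mq^2=1$:
\begin{align*}
q^2\textstyle\sum_x\gamma_{x,y}\gamma_{x,y'}^*
&=q^2\textstyle\sum_x\bc{x}{y'/y}\,v_yww^*v_{y'}^*=\delta_{y,y'}\,v_yww^*v_y^*,\\
q^2\textstyle\sum_y\gamma_{x,y}^*\gamma_{x',y}
&=q^2\textstyle\sum_y\bc{x/x'}{y}\,v_xw^*wv_{x'}^*=\delta_{x,x'}\,v_xw^*wv_x^*.
\end{align*}
Every other product occurring in an off-diagonal entry is zero, because by
\eqref{eqsupp} two orthogonal projections meet in its middle. For instance, in
$\alpha^*_{x,y}\gamma^*_{x,y'}$ these are $p_{y-x}$ and $p_{-x}$, and in
$\gamma^*_{x,y}\alpha_{x',y}$ they are $p_y$ and $p_{y-x'}$. Thus $u^*u$ and $uu^*$
are diagonal matrices, with entries
\begin{align*}
(u^*u)_{(+,y),(+,y)}&=\textstyle\sum_ts_t^*s_t+\sum_xv_xw^*wv_x^*,\\
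(u^*u)_{(-,y),(-,y)}&=v_yww^*v_y^*+\textstyle\sum_xv_xs_{y/x}s_{y/x}^*v_x^*,\\
(uu^*)_{(+,x),(+,x)}&=v_x\bigl(w^*w+\textstyle\sum_ts_ts_t^*\bigr)v_x^*,\\
(uu^*)_{(-,x),(-,x)}&=\textstyle\sum_ts_t^*s_t+\sum_yv_yww^*v_y^*.
\end{align*}
In each line the summands lie in the corners of mutually orthogonal projections
whose sum is $\I$. These projections are, respectively, $f_t$ and $p_{-x}$; $p_y$
and $p_{y-x}$; $p_{-x}$ and $p_{x(t-1)}$; $f_t$ and $p_y$. Hence all entries equal
$\I$ if and only if every summand equals the corresponding projection, which is
\eqref{eqrel}.
\end{proof}

Consequently $A$ is the universal $\star$-algebra generated by $F$ and by elements
$s_t\in p_{t-1}Af_t$, $w\in p_1Ap_{-1}$ satisfying \eqref{eqrel}. We abbreviate
$s=s_1$. Note that $s^*s=f_1$ is a subprojection of $ss^*=p_0$.

To describe $A$ concretely, introduce the index set
\[
\mc{I}=\kx\sqcup\{(j,t)\,|\,j\ge1,\ t\in\kx\setminus\{1\}\}.
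\]
The \textbf{level} $|i|$ of an index is $0$ for $i\in\kx$ and $j$ for $i=(j,t)$.
There are $m$ indices of level $0$ and $m-1$ indices of each positive level. Define
elements $E_i\in Ap_1$ $(i\in\mc{I})$ and $c\in p_1Ap_1$ by
\begin{equation}\label{eqE}
E_x=v_xp_1,\qquad E_{(1,t)}=s_t^*E_{t-1},\qquad E_{(j+1,t)}=s^*E_{(j,t)},\qquad
c=wE_{-1}.
\end{equation}
The element $c$ is a unitary of the corner $p_1Ap_1$. Its powers are taken in this
corner, so $c^0=p_1$. Finally, put
\[
J=\lin\{E_i\,c^nE_{i'}^*\,|\,i,i'\in\mc{I},\ n\in\ZZ\}.
\]

\begin{proposition}\label{propalg}
There is a $\star$-isomorphism $\pi\colon A\to\mc{A}_{m-1}$. For a suitable
identification of $\mc{I}$ with $\ZZ_+$ it sends $E_ic^nE_{i'}^*$ to
$e_{i,i'}\otimes z^n$, and in particular maps $J$ onto $\mc{J}$. It is injective on
the group $F$, and $E_i^*E_{i'}=\delta_{i,i'}p_1$.
\end{proposition}

\begin{proof}
Let $\{\phi_i\}_{i\in\mc{I}}$ be the standard basis of $\ell^2(\mc{I})$. Let $F$
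act on it by
\begin{gather*}
n_b\phi_x=\psi(bx)\phi_x,\qquad v_a\phi_x=\phi_{ax},\qquad
n_b\phi_{(j,t)}=\phi_{(j,t)},\\
v_a\phi_{(1,t)}=\bc{a}{t}^{-1}\phi_{(1,t)},\qquad
v_a\phi_{(j,t)}=\phi_{(j,t)}\quad(j\ge2).
\end{gather*}
This action is faithful already on level $0$. The element $p_x$ $(x\neq0)$ acts as
the projection onto $\phi_x$, the element $f_t$ $(t\neq1)$ as the projection onto
$\phi_{(1,t)}$, and $f_1$ as the projection onto the levels $\ge2$. Hence the
operators
\[
\pi(s)=\sum_{j\ge1,\,t\ne1}e_{(j,t),(j+1,t)}\otimes\I,\qquad
\pi(s_t)=e_{t-1,(1,t)}\otimes\I\quad(t\ne1),\qquad
\pi(w)=e_{1,-1}\otimes z
\]
satisfy \eqref{eqrel}, and we obtain a $\star$-homomorphism
$\pi\colon A\to\B(\ell^2(\mc{I}))\otimes\mathrm{C}(\TT)$. It satisfies
$\pi(E_i)=e_{i,1}\otimes\I$ and $\pi(c)=e_{1,1}\otimes z$, where $1\in\kx$. In
particular $\pi$ is injective on $J$.

Next we check that $J$ is an ideal. We have $E_x\in p_xA$, $E_{(1,t)}\in f_tA$ and
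$E_{(j,t)}\in f_1A$ for $j\ge2$. Therefore $F$ acts on the elements $E_i$ by the
same formulas as on the vectors $\phi_i$. By \eqref{eqrel} and \eqref{eqE}, the
only nonzero products of the remaining generators and their adjoints with the
elements $E_i$ are
\begin{gather*}
sE_{(j+1,t)}=E_{(j,t)},\qquad s^*E_{(j,t)}=E_{(j+1,t)},\qquad
s_tE_{(1,t)}=E_{t-1},\qquad s_t^*E_{t-1}=E_{(1,t)},\\
wE_{-1}=E_1c,\qquad w^*E_1=E_{-1}c^{-1},
\end{gather*}
where $t\ne1$. Thus $J$ is a left ideal, and it is selfadjoint.

The ideal $J$ contains $p_x=E_xE_x^*$ for $x\ne0$ and $f_t=E_{(1,t)}E_{(1,t)}^*$
for $t\ne1$. So in $A/J$ we have $p_0=f_1=\I$, all elements of $F$ equal $\I$,
$w=0$, $s_t=0$ for $t\ne1$, and $s$ is unitary. It follows that $A$ is spanned by
$J$ and the elements $\I,s^n,s^{*n}$ $(n\ge1)$.

Enumerate $\mc{I}$ level by level, using the same order of the parameters $t$ on
every positive level. Then $\pi(s)-T^{*(m-1)}\otimes\I\in\mc{J}$. Hence
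$\pi(A)=\mc{A}_{m-1}$, and the operators $\pi(\I),\pi(s^n),\pi(s^{*n})$ are
linearly independent modulo $\mc{J}$. This shows that $\pi$ is injective. The
formula for $E_i^*E_{i'}$ now follows by applying $\pi$.
\end{proof}

We are in a position to introduce the quantum group.

\begin{theorem}\label{thmexist}
There is a compact matrix quantum group $\GG_k$ with
$\Pol(\GG_k)=A\simeq\mc{A}_{m-1}$ and
\[
\Delta(g)=g\otimes g\quad(g\in F),\qquad
\Delta(u_{i,j})=\sum_lu_{i,l}\otimes u_{l,j}.
\]
The \cst-algebra $\mathrm{C}^u(\GG_k)$ is isomorphic to the closure of
$\mc{A}_{m-1}$. In particular $\wh{\GG}_k$ is of type I.
\end{theorem}

\begin{proof}
Let $u'=u_{12}u_{13}$, a unitary matrix over $A\otimes A$. Since $q$ is real, it is
again of the form \eqref{equ}, with
\[
\alpha'_{x,y}=\sum_{l\in\kx}\bigl(\alpha_{x,l}\otimes\alpha_{l,y}
-q\gamma^*_{x,l}\otimes\gamma_{l,y}\bigr),\qquad
\gamma'_{x,y}=\sum_{l\in\kx}\bigl(\gamma_{x,l}\otimes\alpha_{l,y}
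+\alpha^*_{x,l}\otimes\gamma_{l,y}\bigr).
\]
In matrix form \eqref{eqcov} reads $g\,u=L(g)^*uL(g)$ and $u\,g^{-1}=R(g)^*uR(g)$.
Multiplying two copies of these equations, we see that $u'$ satisfies \eqref{eqcov}
for the representation $g\mapsto g\otimes g$. So $\Delta\colon A\to A\otimes A$ is
a well defined $\star$-homomorphism, and it extends to the enveloping \cst-algebra.
By Proposition \ref{propalg} and Lemma \ref{lemAN}, this \cst-algebra contains $A$
and is isomorphic to the closure of $\mc{A}_{m-1}$.

The matrix $(u_{i,j}^*)$ equals $QuQ^{-1}$ for the scalar block matrix
$Q=\left(\begin{smallmatrix}0&-q\\1&0\end{smallmatrix}\right)$, hence it is
invertible. Now Woronowicz's criterion applies to $u\oplus\bigoplus_{g\in F}g$.
\end{proof}

The quotient map $A\to A/J\simeq\Pol(\TT)$ sends each $g\in F$ to $\I$ and $u$ to
a diagonal matrix. It makes $\TT$ a closed subgroup of $\GG_k$, which acts on
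$e_x^{\pm}$ with weight $\pm1$ and acts trivially in the one-dimensional
representations $g\in F$.

\section{Representations of $\GG_k$}\label{secrep}
By \eqref{eqcov}, for $g\in F$ we have
\[
u_{R(g)\xi,R(g)\eta}\,u_{L(g)\xi',L(g)\eta'}
=u_{\xi,\eta}\,g^{-1}g\,u_{\xi',\eta'}=u_{\xi,\eta}\,u_{\xi',\eta'},
\]
so $R(g)\otimes L(g)$ is an intertwiner of the tensor square of $u$. For $n\ge1$
let $V_n\subseteq\msf{H}^{\otimes n}$ be the subspace on which
$R(n_b)\otimes L(n_b)$, placed on any two consecutive factors, acts as $\psi(b)$
for all $b\in k$. It is an invariant subspace. We use the same symbol for the
resulting representation and write $\chi_n$ for its character. Thus $V_1=u$.

The operators $R(n_b)\otimes L(n_b)$ are diagonal. By \eqref{eqLR} they act as
$\psi(b)$ precisely on the basis vectors $e^+_x\otimes e^+_1$,
$e^-_x\otimes e^+_{x+1}$ and $e^-_{-1}\otimes e^-_x$. Therefore $V_n$ has an
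orthonormal basis consisting of the vectors
\begin{equation}\label{eqbasis}
\begin{aligned}
&e^+_x\otimes(e^+_1)^{\otimes(n-1)}&&(x\in\kx),\\
&(e^-_{-1})^{\otimes(j-1)}\otimes e^-_x\otimes e^+_{x+1}\otimes
 (e^+_1)^{\otimes(n-j-1)}&&(1\le j\le n-1,\ x\in\kx\setminus\{-1\}),\\
&(e^-_{-1})^{\otimes(n-1)}\otimes e^-_x&&(x\in\kx).
\end{aligned}
\end{equation}
Their weights with respect to $\TT$ are $n$, $n-2j$ and $-n$ respectively.

\begin{lemma}\label{lemnofix}
For $n\ge1$ the representation $V_n$ has no nonzero invariant vectors.
\end{lemma}

\begin{proof}
Let $L(g)$ act on the first tensor factor. It commutes with every $R(n_b)$, so it
preserves $V_n$. By \eqref{eqcov} the coefficients of $V_n$ satisfy
$g\,(V_n)_{\xi,\eta}=(V_n)_{L(g)\xi,L(g)\eta}$. Hence, if $\eta\ne0$ is invariant,
then $L(g)\eta$ spans a copy of the one-dimensional representation $g$. These
representations are pairwise distinct and trivial on $\TT$, so the weight zero
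subspace of $V_n$ has dimension at least $m(m+1)$. According to \eqref{eqbasis},
its dimension is at most $m-1$.
\end{proof}

Next we compute the characters. Put $\theta=f_1s\in f_1Af_1$ and take its powers in
this corner, so that $\theta^n=f_1s^n$ for $n\ge0$. We have $\theta\theta^*=f_1$.
Consequently the selfadjoint elements
\[
C_n=\sum_{j=0}^n\theta^{*j}\theta^{n-j}\quad(n\ge0),\qquad C_{-1}=0
\]
satisfy the Chebyshev recursion $C_1C_n=C_{n+1}+C_{n-1}$ $(n\ge0)$. It is
convenient to set $\chi_0=(m+1)f_1$, so that $m\chi_0=\sum_{g\in F}g$.

\begin{lemma}\label{lemchar}
We have $\chi_n=mC_n-C_{n-2}$ for $n\ge1$. If $1\le n\le n'$, then
\begin{equation}\label{eqprod}
\chi_n\chi_{n'}=\chi_{n'}\chi_n
=m\chi_{n'+n}+(m-1)\sum_{j=1}^{n-1}\chi_{n'+n-2j}+m\chi_{n'-n}.
\end{equation}
\end{lemma}

\begin{proof}
The diagonal entries of $u$ are $\alpha_{x,x}=v_xs$ and $\alpha_{x,x}^*=s^*v_x^*$.
We will use the equalities $s=p_0s$, $v_as^*=s^*$ and $\sum_av_ap_0=mf_1$. The
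first row of \eqref{eqbasis} contributes to $\chi_n$ the element
$\sum_xv_xs^n=m\theta^n$, and the last row contributes $m\theta^{*n}$. As $x$ runs
over $\kx\setminus\{-1\}$, the quotient $(x+1)/x$ runs over $\kx\setminus\{1\}$.
Hence for a fixed $j$ the middle row contributes
\[
\sum_{x\neq0,-1}s^{*j}v_x^*v_{x+1}s^{n-j}=s^{*j}(mf_1-p_0)s^{n-j}
=m\,\theta^{*j}\theta^{n-j}-\theta^{*(j-1)}\theta^{n-j-1},
\]
where we used $s^*p_0s=f_1$. Adding the contributions gives the first formula.

In particular all $\chi_n$ are polynomials in $C_1$, so they commute. The first
formula also gives $C_1\chi_{n'}=\chi_{n'+1}+\chi_{n'-1}$ for all $n'\ge1$; for
$n'=1$ this reads $m(C_2+C_0)=\chi_2+(m+1)C_0$. By induction on $n$ we get
$C_n\chi_{n'}=\sum_{j=0}^n\chi_{n'+n-2j}$ for $n\le n'$, and \eqref{eqprod}
follows.
\end{proof}

\begin{theorem}\label{thmirr}
The irreducible representations of $\GG_k$ are, without repetitions, the
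one-dimensional representations $g\in F$ and the selfconjugate representations
$V_n$ $(n\ge1)$. We have $g\otimes V_n\simeq V_n\otimes g\simeq V_n$, and for
$1\le n\le n'$
\[
V_n\otimes V_{n'}\simeq V_{n'}\otimes V_n\simeq
V_{n'+n}^{\oplus m}\ \oplus\ \bigoplus_{j=1}^{n-1}V_{n'+n-2j}^{\oplus(m-1)}
\ \oplus\
\begin{cases}V_{n'-n}^{\oplus m}&n<n',\\ \bigoplus_{g\in F}g&n=n'.\end{cases}
\]
The operator $\rho_u$ acts on $e^{\pm}_x$ as $m^{\pm1/2}$, so $\GG_k$ is not of Kac
type. The classical and quantum dimensions are
\[
\dim V_n=2m+(n-1)(m-1),\qquad\Tr\rho_{V_n}=(m+1)\,m^{n/2}.
\]
\end{theorem}

\begin{proof}
Lemma \ref{lemnofix} says that $h(\chi_n)=0$ for $n\ge1$, and
$h(m\chi_0)=h(\sum_gg)=1$. Since the characters $\chi_n$ are selfadjoint,
\eqref{eqprod} yields $h(\chi_n^*\chi_{n'})=\delta_{n,n'}$ for $n,n'\ge1$. So the
representations $V_n$ are irreducible, selfconjugate and pairwise inequivalent. The
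fusion rules follow from \eqref{eqprod} and from $\chi_n\in f_1Af_1$. They show
that the listed representations are closed under taking components of tensor
products. As their coefficients generate $A$, the list is complete.

From $S(u_{i,j})=u_{j,i}^*$ we get $S(\alpha_{x,y})=\alpha_{y,x}^*$,
$S(\alpha_{x,y}^*)=\alpha_{y,x}$ and $S(\gamma_{x,y})=-q\gamma_{y,x}$. Hence
\[
S^2(\alpha_{x,y})=\alpha_{x,y},\qquad S^2(\gamma_{x,y})=m^{-1}\gamma_{x,y},\qquad
S^2(\gamma_{x,y}^*)=m\,\gamma_{x,y}^*,
\]
which determines $\rho_u$ by \eqref{eqmod}. The dimensions are now read off from
\eqref{eqbasis}:
\[
\Tr\rho_{V_n}=m\,(m^{n/2}+m^{-n/2})+(m-1)\sum_{j=1}^{n-1}m^{n/2-j}=(m+1)m^{n/2}.
\qedhere
\]
\end{proof}

\begin{remark}
The elements $H_0=f_1$ and $H_n=m^{n/2-1}\chi_n$ $(n\ge1)$ satisfy
\[
H_1^2=H_2+(m+1)H_0,\qquad H_1H_n=H_{n+1}+mH_{n-1}\quad(n\ge2).
\]
These are the relations between the Hecke operators of the $(m+1)$-regular tree
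(\cite{Serre}).
\end{remark}

\section{Modular objects on the level of direct integrals}\label{secplanch}
For $\lambda\in\TT$ let $\pi_\lambda$ be the representation of $A$ on
$\ell^2(\mc{I})$ obtained from $\pi$ by evaluation at $z=\lambda$. By Lemma
\ref{lemAN}, the space $\Irr(\wh\GG_k)$ consists of a circle of characters and the
circle $\{\pi_\lambda\}_{\lambda\in\TT}$. This is the same picture as for
$\SU_q(2)$, whose Plancherel data are computed in \cite[Section 7.1]{Krajczok}. Let
$\md\lambda$ be the normalized Lebesgue measure and define a strictly positive
selfadjoint operator $D$ on $\ell^2(\mc{I})$ by
\[
D\phi_i=(m+1)^{1/2}\,m^{|i|/2}\,\phi_i\qquad(i\in\mc{I}).
\]
Note that $\Tr D^{-2}=\frac{1}{m+1}\bigl(m+(m-1)\sum_{j\ge1}m^{-j}\bigr)=1$.

\begin{theorem}\label{thmplanch}
The Haar integral of $\GG_k$ is given by
\begin{equation}\label{eqhaar}
h(a)=\int_\TT\Tr\bigl(D^{-1}\pi_\lambda(a)D^{-1}\bigr)\md\lambda\qquad(a\in A),
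\end{equation}
and the map $\Lambda_h(a)\mapsto\int_\TT^\oplus\pi_\lambda(a)D^{-1}\md\lambda$
extends to a unitary from $\LL^2(\GG_k)$ onto
$\int_\TT^\oplus\HS(\ell^2(\mc{I}))\md\lambda$. Thus the Plancherel measure of
$\wh\GG_k$ is the Lebesgue measure on $\{\pi_\lambda\}_{\lambda\in\TT}$, and
$D_{\pi_\lambda}=D$. Moreover, for real $r$,
\[
\pi_\lambda(\sigma_r(a))=D^{-2\mathrm{i}r}\pi_\lambda(a)D^{2\mathrm{i}r},\qquad
\pi_\lambda\circ\tau_r=\pi_{m^{-\mathrm{i}r}\lambda}.
\]
\end{theorem}

\begin{proof}
By \eqref{eqmod} and Theorem \ref{thmirr}, both groups fix $F$ and
\[
\sigma_r(s_t)=m^{\mathrm{i}r}s_t,\qquad\sigma_r(w)=w,\qquad
\tau_r(s_t)=s_t,\qquad\tau_r(w)=m^{-\mathrm{i}r}w.
\]
Since $\pi(s_t)$ lowers the level by one and $\pi(w)$ preserves it, this proves the
last two formulas. It also gives $\sigma_{-\mathrm{i}}(E_ic^n)=m^{-|i|}E_ic^n$ and
$\tau_r(c)=m^{-\mathrm{i}r}c$. Invariance of $h$ under the scaling group implies
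$h(c^n)=0$ for $n\neq0$, while $h(p_1)=\frac1{m+1}$ by the definition of $p_1$.
Hence
\[
h(E_ic^nE_{i'}^*)=m^{-|i|}\,h(E_{i'}^*E_ic^n)
=\delta_{i,i'}\,\delta_{n,0}\,\tfrac{m^{-|i|}}{m+1}.
\]
So the two sides of \eqref{eqhaar} are states which agree on $J$. On the
projections $P_n=\sum_{|i|\le n}E_iE_i^*\in J$ their common values tend to
$\Tr D^{-2}=1$. By the Cauchy--Schwarz inequality, the value of either state at
$a\in A$ is the limit of its values at $P_naP_n\in J$. This proves \eqref{eqhaar}.

It follows that the map in the statement is isometric. Its range contains the
fields $\lambda\mapsto\lambda^ne_{i,i'}D^{-1}$, which are linearly dense.
\end{proof}

\begin{corollary}
The Haar integral is faithful on $\mathrm{C}^u(\GG_k)$, so $\GG_k$ is coamenable
and we may write $\mathrm{C}(\GG_k)$ for this \cst-algebra. We have
$\LL^\infty(\GG_k)\simeq\LL^\infty(\TT)\bar\otimes\B(\ell^2(\ZZ_+))$.
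\end{corollary}

For $\SU_q(2)$ all eigenvalues of the operators $D_\pi$ are simple. Here the lowest
eigenvalue has multiplicity $m$, and the others have multiplicity $m-1$.

\section{Subquotients and finiteness properties}\label{secsub}
The algebra $A$ is graded by $\ZZ/2\ZZ$, with the elements of $F$ even and the
entries of $u$ odd. The even part $A^{\mathrm{ev}}$ is spanned by $F$ and by the
coefficients of the representations $V_{2n}$. It is the Hopf $\star$-algebra of the
quotient of $\GG_k$ by the central subgroup $\{\pm1\}\subseteq\TT$. We can now
state our two main conclusions. The first is of purely algebraic nature.

\begin{theorem}\label{thmring}
The algebra $A=\Pol(\GG_k)$ is a finitely generated cosemisimple Hopf algebra of
Gelfand--Kirillov dimension $3$. Neither $A$ nor $A^{\mathrm{ev}}$ is left or right
Noetherian, and neither is directly finite. Every finite dimensional $A$-module is
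annihilated by $J$.
\end{theorem}

\begin{proof}
The Hopf algebra of a compact quantum group is cosemisimple. By Theorem
\ref{thmirr} the entries of $u$ generate $A$ as an algebra. For $n\ge2$, their
products of length at most $n$ span a space of dimension
\[
m(m+1)+\sum_{j=1}^n\bigl(2m+(j-1)(m-1)\bigr)^2,
\]
which is a polynomial in $n$ of degree $3$.

The projections $P_n=\sum_{|i|\le n}E_iE_i^*$ are even and strictly increasing, so
they generate strictly increasing chains of left ideals and of right ideals in both
algebras. The even element $Y=\theta^2+\I-f_1$ satisfies $YY^*=\I$, whereas
$\I-Y^*Y=P_3-P_1\ne0$. Finally, the idempotents $E_iE_i^*$ are mutually orthogonal,
equivalent and infinite in number. They therefore act as zero on any finite
dimensional module, and they generate the ideal $J$.
\end{proof}

The second conclusion is that no $q$-deformation can be extracted from $\GG_k$.

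\begin{theorem}\label{thmsub}
Every subquotient of $\GG_k$ is one of the following:
\begin{enumerate}[label=\arabic*)]
\item the dual of a subquotient of the finite group $F$,
\item a circle or a finite cyclic group,
\item $\GG_k$ or $\GG_k/\{\pm1\}$.
\end{enumerate}
In particular, every subquotient of $\GG_k$ whose Hopf algebra is Noetherian, or
has no zero divisors, is of Kac type.
\end{theorem}

\begin{proof}
A Hopf $\star$-subalgebra $B$ is spanned by the coefficients of a family of
irreducible representations which is closed under taking components of tensor
products. If this family contains no $V_n$, then $B$ is the group algebra of a
subgroup of $F$, and its quotients are as in 1). Suppose that it contains some
$V_n$. The decomposition of $V_n\otimes V_n$ shows that it contains $F$ and $V_2$,
hence all $V_{2j}$. If $n\ge3$ is odd, then $V_2\otimes V_n$ contains $V_{n-2}$, so
the family contains $V_1$ whenever it contains a representation with an odd index.
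Thus $B=A^{\mathrm{ev}}$ or $B=A$.

Let $I$ be a nonzero Hopf $\star$-ideal in one of these two algebras $B$. The
element $c$ is odd and $E_i$ has the parity of $|i|$, so $E'_i=E_ic^{|i|}$ belongs
to $B$. Take a nonzero $a\in I$. Some matrix entry of $\pi(a)$ is nonzero, hence
$(E'_i)^*aE'_{i'}\ne0$ for some $i,i'$. This element lies in $I\cap p_1Ap_1$, so it
is a Laurent polynomial in $c$. The ideal $I$ is invariant under $S^2$, and
$S^2(c^n)=m^{-n}c^n$. Therefore $I$ contains a power of $c$, and consequently
contains $p_1$. The space $J\cap B$ is spanned by the elements $E'_ic^n(E'_{i'})^*$
with $c^n\in B$, so $J\cap B\subseteq I$. Thus $B/I$ is a quotient of the Hopf
algebra $B/(J\cap B)\subseteq\Pol(\TT)$, and we are in case 2).

The quantum groups in 1) and 2) are of Kac type. By Theorem \ref{thmring}, the Hopf
algebras in 3) are not Noetherian and contain nontrivial idempotents.
\end{proof}

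The Hopf algebra of a $q$-deformation of a compact connected Lie group is a
Noetherian domain. Its twists by cochains on the dual of the maximal torus
(\cite{LevSoib,NYtwist}) are again domains, since twisting only rescales products
of elements which are homogeneous for a grading by a lattice. This gives the result
announced in the introduction.

\begin{corollary}
The discrete quantum group $\wh\GG_k$ is finitely generated, non-unimodular, of
type I and of polynomial growth. Nevertheless, no $q$-deformation of a compact
connected Lie group, twisted or not, is a subquotient of $\GG_k$ unless it is of
Kac type.
\end{corollary}

\section{Examples}\label{secex}

\subsection{The field with three elements}
Let $k=\FF_3$, so that $m=2$, $q=\pm1/\sqrt2$ and $F$ is the symmetric group on
three letters. The algebra $\mc{A}_1$ is generated by $\alpha=T^*\otimes\I$ and
$\gamma=e_{0,0}\otimes z$, which satisfy the defining relations of $\SU_q(2)$ with
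the parameter set to zero. The closure of $\mc{A}_1$ is isomorphic to
$\mathrm{C}(\SU_{q'}(2))$ for every $q'$ with $0<|q'|<1$
(\cite[Appendix A2]{Woronowicz}). Theorems \ref{thmexist} and \ref{thmirr} give the
following.

\begin{corollary}
The \cst-algebra $\mathrm{C}(\SU_{q'}(2))$ carries a compact quantum group
structure whose Hopf $\star$-algebra is $\mc{A}_1$. This quantum group has six
one-dimensional representations and exactly one irreducible representation of each
dimension $4,5,6,\dotsc$. In particular it is not isomorphic to $\SU_{q''}(2)$ for
any $q''$.
\end{corollary}

To write it out, enumerate $\mc{I}$ as $-1,\,1,\,(1,-1),\,(2,-1),\dotsc$ and omit
the tensor signs. Then $s=\sum_{j\ge2}e_{j,j+1}$, and with $\kx$ ordered as $1,-1$
the fundamental representation is
\[
u=\begin{pmatrix}
s&e_{1,2}&-q\ov{z}\,e_{0,1}&-q\ov{z}\,e_{0,0}\\
e_{0,2}&s-2e_{2,3}&-q\ov{z}\,e_{1,1}&q\ov{z}\,e_{1,0}\\
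z\,e_{1,0}&z\,e_{0,0}&s^*&e_{2,1}\\
z\,e_{1,1}&-z\,e_{0,1}&e_{2,0}&s^*-2e_{3,2}
\end{pmatrix}.
\]
The density $D^{-2}$ of the Haar integral has eigenvalues
$\frac13,\frac13,\frac16,\frac1{12},\dotsc$. For $\SU_{1/\sqrt2}(2)$ the
corresponding eigenvalues are $\frac12,\frac14,\frac18,\dotsc$.

\subsection{Graph algebras and quantum lens spaces}
Consider the graph with two vertices, one loop at each of them, and $N$ edges from
the first vertex to the second. Send the vertices to $\I-e_{0,0}$ and $e_{0,0}$,
the loops to $T^N(\I-e_{0,0})$ and $z\,e_{0,0}$, and the remaining edges to
$e_{1,0},\dotsc,e_{N,0}$. These operators satisfy the Cuntz--Krieger relations and
generate $\mc{A}_N$. All edges go to elements of degree one for the grading of
$\mc{A}_N$ given by $\deg T^N=1$ and
$\deg(z^ne_{i,j})=n+\lceil i/N\rceil-\lceil j/N\rceil$. By the graded uniqueness
theorem (\cite{Tomforde}), $\mc{A}_N$ is the Leavitt path algebra of this graph.
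The corresponding graph \cst-algebra is the algebra of functions on the quantum
lens space $L_{q'}(N;1,1)$ (\cite{HongSzymanski}). Hence we obtain our last result.

\begin{corollary}
If $N\ge1$ and $N+2$ is a prime power, then the Leavitt path algebra $\mc{A}_N$ is
a Hopf $\star$-algebra, and the quantum lens space $L_{q'}(N;1,1)$ admits a
structure of a compact quantum group.
\end{corollary}

We do not know whether the condition on $N$ is necessary, nor whether the quantum
groups $\GG_k$ have analogues associated with irreducible root systems of higher
rank.

\end{document}
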